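# A Sharp Criterion for Phase Transition in the 1d Long Range Random Field Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Ising chain with a ferromagnetic interaction $J$, regularly varying of index $-2+\alpha$, $0<\alpha<1$, in a random field with independent, identically distributed, symmetric values. No moment condition is imposed. We prove that a phase transition occurs at some positive strength of the field if and only if $\sum_j\exp\{-C\,8^jJ(2^j)^2\}<\infty$ for some $C$. When it does, it occurs for weak fields at every temperature below the critical temperature of the pure model, and the magnetization tends to the pure one. This covers $J(n)=n^{-2+\alpha}$ for all $\alpha\in(\frac12,1)$. The threshold lies at $J(n)=n^{-3/2}(\ln\ln n)^{1/2}$.

## 1 Introduction

The Ising chain with interaction $J(n)=n^{-2+\alpha}$ is magnetized at low temperature when $0\le\alpha<1$. This is due to Dyson [Dy] for $\alpha>0$ and to Fröhlich & Spencer [FS] for $\alpha=0$. The contours of [FS] were given a geometrical form, suited to $\alpha>0$, in [CFMP].

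A weak random field may destroy this order, as predicted by Imry & Ma [IM]. For nearest neighbour interactions it does so in dimension $d\le2$, by Aizenman & Wehr [AW], and it does not in dimension $d\ge3$, by Bricmont & Kupiainen [BK]. Ding & Zhuang [DZ] found a short proof of the latter result. Ding, Liu & Xia [DLX] extended it to all temperatures below the critical one.

For the long range chain, [AW] gives uniqueness when $\alpha\le\frac12$. Cassandro, Orlandi & Picco [COP] proved a phase transition for $\frac12<\alpha<\frac{\ln3}{\ln2}-1$, with $J(1)$ large and subgaussian fields. Ding, Huang & Maia [DHM] reached the whole range $\frac12<\alpha<1$ without the condition on $J(1)$, for gaussian fields. Both results require the temperature to be sufficiently low, and both concern power laws.

The Imry & Ma argument suggests a finer picture. Let $\mathcal E(L)$ be the total interaction between an interval of length $L$ and its complement. A field of strength $\theta$ can reverse the interval with probability about $\exp\{-c\,\mathcal E(L)^2/(\theta^2L)\}$. One may therefore expect order to survive exactly when these probabilities are summable over $L=2^j$.

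In this paper we prove that this is the correct criterion for regularly varying interactions. We go beyond [COP] and [DHM] in three respects.

1. The phase transition holds at every temperature below the pure critical temperature.
2. The law of the field is an arbitrary symmetric law.
3. The condition on $J$ is necessary as well as sufficient. For $J(n)\sim n^{-3/2}(\ln\ln n)^\gamma$ it reads $\gamma\ge\frac12$.

We use no contours. At each scale a configuration is cut into domains by a variational problem. This construction is close to the extrema of Neveu & Pitman [NP], which are applied to the random field of the nearest neighbour chain in [CGH]; here it is applied to the spins. The key observation is that, for convex $J$, any two domains interact ferromagnetically whatever their internal structure.

Several other ingredients come from earlier work. We reverse spins and fields together as in [DZ]. We control the resulting free energy by a dyadic coarse graining in the manner of Fisher, Fröhlich & Spencer [FFS], as is also done in [DHM]. The induction which tolerates one bad block is of the kind used in [DGT]. For uniqueness we use the martingale of [AW], with a Borel–Cantelli argument in place of the central limit theorem.

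Our existence proof does not cover asymmetric fields or interactions that are not regularly varying, and it gives no information on the decay of correlations.

## 2 Model, notations and main results

### 2.1. The model and the main results

Let $J:\mathbb N\to[0,\infty)$ be summable and let $\beta,\theta\in(0,\infty)$. Let $h=(h_i)_{i\in\mathbb Z}$ be i.i.d. real random variables on $(\Omega,\mathcal B,\mathbb P)$, not almost surely constant. For finite $\Lambda\subset\mathbb Z$ and $\sigma\in\{-1,1\}^\Lambda$ put
$$H_\Lambda(\sigma)=-\sum_{i<j\in\Lambda}J(j-i)\sigma_i\sigma_j,\qquad H^\xi_\Lambda(\sigma)=H_\Lambda(\sigma)-\sum_{i\in\Lambda,\,j\notin\Lambda}J(|i-j|)\sigma_i\xi_j-\theta\sum_{i\in\Lambda}h_i\sigma_i .$$
Here $\xi\in\{-1,1\}^{\mathbb Z}$, or $\xi=0$ for free boundary conditions. We write $\mu^\xi_\Lambda=\mu^\xi_\Lambda[h]$ for the Gibbs measure at inverse temperature $\beta$ and $Z^\xi_\Lambda[h]$ for its partition function.

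By the FKG inequalities the limits $\mu^\pm[h]$ of $\mu_\Lambda^\pm[h]$ exist for every $h$. The Gibbs measure is unique if and only if $\mu^+(\sigma_i)=\mu^-(\sigma_i)$ for all $i$. By ergodicity this has probability $0$ or $1$. For a symmetric law set
$$m(\beta,\theta)=\mathbb E\,\mu^+(\sigma_0)=-\mathbb E\,\mu^-(\sigma_0).$$
Then $m(\beta,\theta)>0$ if and only if $\mu^+\ne\mu^-$ almost surely. Let $m^*(\beta)$ be the spontaneous magnetization without field, and let $\beta_c=\inf\{\beta:m^*(\beta)>0\}$. We also set
$$s^2=\mathbb E\min(\theta^2h_0^2,1),\qquad \mathcal E(n)=\sum_{i\in[1,n],\,j\notin[1,n]}J(|i-j|),\qquad b_j=2^{-j}\mathcal E(2^j)^2 .$$
The function $\mathcal E$ is nondecreasing. For any fixed law, $s\to0$ as $\theta\to0$. We consider two conditions on $J$.

**(R)** $J$ is positive and regularly varying of index $-2+\alpha$, with $0<\alpha<1$.

**(S)** $\sum_{j\ge0}e^{-C_0b_j}<\infty$ for some $C_0>0$.

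Under (R) one has $b_j\asymp8^jJ(2^j)^2$. Moreover $J(n)\ge cn^{-2}$, so [FS] and the Griffiths inequalities give $\beta_c<\infty$ and $m^*(\infty):=\lim_{\beta\to\infty}m^*(\beta)=1$.

**Theorem 2.1.** *Assume (R) and (S). For all $\beta_1>\beta_c$ and $\varepsilon>0$ there is $s_0>0$ such that, for all $\beta\ge\beta_1$, all symmetric laws and all $\theta$ with $s\le s_0$,*
$$m^*(\beta)-\varepsilon\le m(\beta,\theta)\le m^*(\beta).$$
*In particular, if $\varepsilon<m^*(\beta_1)$, then $\mu^+\neq\mu^-$ almost surely.*

**Theorem 2.2.** *Let $J\ge0$ be any summable interaction for which (S) fails. Then for every $\beta$, every $\theta>0$ and every nondegenerate law, the Gibbs measure is almost surely unique.*

**Corollary 2.3.** *Assume (R) and fix a nondegenerate symmetric law. The following are equivalent.*

1. *There is a phase transition for some $\beta$ and some $\theta>0$.*
2. *For every $\beta>\beta_c$ there is a phase transition for all small $\theta$.*
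3. *Condition (S) holds.*

*For $J(n)\sim n^{-2+\alpha}$, (S) means $\alpha>\frac12$. For $J(n)\sim n^{-3/2}(\ln\ln n)^\gamma$, it means $\gamma\ge\frac12$.*

The corollary is immediate from the two theorems, since $b_j\asymp2^{(2\alpha-1)j}$ in the first example and $b_j\asymp(\ln j)^{2\gamma}$ in the second.

**Remark.** The upper bound in Theorem 2.1 is known. By [DSS, Theorem 1.1], in a finite ferromagnet the difference $\mu_\Lambda^+(\sigma_0)-\mu^-_\Lambda(\sigma_0)$ is largest when the field vanishes. Hence $m(\beta,\theta)\le m^*(\beta)$ always. In particular there is uniqueness for $\beta<\beta_c$, so $\beta_c$ cannot be lowered in Theorem 2.1.

The method also gives the exponential bound of [COP], with a different constant. The next statement applies to $J(n)=n^{-2+\alpha}$ for all $\alpha\in(\frac12,1)$, with any $J(1)\ge1$.

**Theorem 2.4.** *Assume (R) and (S), that $J$ is convex, and that $h_0$ is symmetric with $\mathbb E e^{xh_0}\le e^{x^2/2}$ for all real $x$. There is $c=c(J)>0$ such that, whenever $\bar b=\min(\beta,\theta^{-2})$ is large enough,*
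$$\mathbb P\big[\mu^+(\sigma_0=-1)<e^{-c\bar b}\big]\ge1-e^{-c\bar b}.$$

Theorem 2.1 is proved in Section 3, using two estimates proved in Section 4. Theorem 2.4 is proved at the end of Section 4, and Theorem 2.2 in Section 5.

### 2.2. Geometrical description of the spin configurations

Until the end of Section 4 we assume (R). Unless stated otherwise, $c$ and $C$ are positive constants depending only on $J$. Put
$$w(n)=(2-\alpha)(3-\alpha)\frac{J(n)}{n^2},\qquad \bar J(n)=\sum_{p,q\ge0}w(n+p+q).\tag{2.1}$$
The function $\bar J$ is decreasing. Karamata's theorem and Potter's bounds [BGT, §1.5] give $\bar J(n)/J(n)\to1$ and
$$\mathcal E(n)\asymp n^2\bar J(n)\asymp\sum_{r\le n}r\bar J(r),\qquad\sum_{i\ge0}\bar J(2^in)\le C\bar J(n),\tag{2.2}$$
$$\mathcal E(n)\ge cn^{\alpha/2},\qquad\mathcal E(n')\le C(n'/n)^{(1+\alpha)/2}\mathcal E(n)\quad(n'\ge n).\tag{2.3}$$
In particular $\bar J(\rho n)\ge c\rho^{-2}\bar J(n)$ for integers $\rho\ge1$.

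**Profiles.** Write $S(I)=\sum_{i\in I}\sigma_i$. A *profile* on an interval $I$ is an element $u\in\{-1,1\}^I$. Its *domains* are the maximal intervals on which it is constant. Consecutive domains are separated by *walls*, and $W(u)$ is the number of walls. For an integer $\Gamma\ge1$, the profile is *$\Gamma$-coarse* if every domain has at least $\Gamma$ sites. Define
$$T_\Gamma(I)=\max_u\Big\{\sum_{i\in I}u_i\sigma_i-2\Gamma\,(W(u)+1)\Big\},\qquad T_\Gamma(\emptyset)=0.$$
A maximizer is called *optimal*. Using constant profiles, and concatenating profiles on adjacent intervals $I,I'$, we get
$$T_\Gamma(I)\ge|S(I)|-2\Gamma,\qquad T_\Gamma(I\cup I')\ge T_\Gamma(I)+T_\Gamma(I').\tag{2.4}$$
Given $u$, we write $v_i=u_i\sigma_i$ and $V(U)=\sum_{i\in U}v_i$.

**Lemma 2.5.** *Let $u$ be optimal with $W(u)\ge1$, let $D$ be a domain, and let $U\subset D$ be an interval. Then:*

(i) *$V(D)\ge\Gamma$, so that $u$ is $\Gamma$-coarse;*

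(ii) *$V(U)\ge0$ if $U$ is adjacent to a wall;*

(iii) *$V(U)\ge T_\Gamma(U)-2\Gamma$.*

*Proof.* Reversing $u$ on $D$ removes at least one wall and changes $\sum u_i\sigma_i$ by $-2V(D)$. This gives (i). If $U$ is adjacent to a wall, reversing $u$ on $U$ does not increase $W$. This gives (ii). Replacing $u$ on $U$ by a profile $u'$ optimal for $U$ increases $W$ by at most $W(u')+2$. This gives (iii). ∎

**The energy difference.** Let $\sum^u$ denote the sum over pairs $i<j$ in $I$ with $u_i\ne u_j$. Set
$$G(u)=H_I(\sigma)-H_I(u\sigma)=2{\sum}^uJ(j-i)v_iv_j,\qquad P_\Gamma(u)={\sum}^u\bar J(j-i+\Gamma).$$
Let $\bar G(u)$ be defined as $G(u)$, with $\bar J$ in place of $J$. For every $\Gamma$-coarse $u$,
$$P_\Gamma(u)\ge c\,W(u)\mathcal E(\Gamma),\qquad|G(u)-\bar G(u)|\le\delta(\Gamma)P_\Gamma(u),\tag{2.5}$$
where $\delta(\Gamma)\to0$ as $\Gamma\to\infty$.

For the first bound, keep for each wall the $\Gamma^2$ pairs formed by the $\Gamma$ sites on either side of it. For the second, note that $|J-\bar J|(d)=o(1)\bar J(d+\Gamma)$ uniformly in $d\ge\Gamma$. At a distance $d<\Gamma$ the sum contains at most $dW(u)$ pairs, and $\sum_{d<\Gamma}d|J-\bar J|(d)=o(\mathcal E(\Gamma))$ by (2.2).

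Put
$$a=\frac{5+\alpha}6<1,\qquad\psi_\Gamma(n)=\Gamma\,(1+n/\Gamma)^a.$$
We say that $\sigma$ is *$(\Gamma,m,M)$-ordered* on an interval $K$ if
$$T_\Gamma(I)\ge m|I|-M\psi_\Gamma(|I|)\quad\text{for every interval }I\subset K.$$

**Lemma 2.6.** *Let $u$ be optimal for $T_\Gamma(I)$, with $W=W(u)\ge1$. Then*
$$\bar G(u)\ge c\,W^3(\Gamma/|I|)^2\mathcal E(\Gamma).\tag{2.6}$$
*If moreover $\sigma$ is $(\Gamma,\underline m,\overline M)$-ordered on $I$, with $\underline m>0$, then*
$$\bar G(u)\ge c_1P_\Gamma(u),\qquad c_1=c_1(J,\underline m,\overline M)>0.\tag{2.7}$$

*Proof.* Let $D,D'$ be domains, with $D$ to the left of $D'$. By (2.1), $\bar J(j-i)=\sum_{x\le i,\,y\ge j}w(y-x)$. Hence
$$\sum_{i\in D,\,j\in D'}\bar J(j-i)v_iv_j=\sum_{x\le\max D,\ y\ge\min D'}w(y-x)\,V\big(D\cap[x,\infty)\big)\,V\big(D'\cap(-\infty,y]\big).\tag{2.8}$$
By Lemma 2.5(ii), every term on the right is nonnegative. Note that $\bar G(u)$ is twice the sum of (2.8) over the pairs of domains of opposite sign.

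Suppose $D,D'$ are adjacent and keep only $x\le\min D$, $y\ge\max D'$. By Lemma 2.5(i), (2.8) is at least $\Gamma^2\bar J(|D|+|D'|)$. At least half of the $W$ adjacent pairs satisfy $|D|+|D'|\le4|I|/W$. For these pairs (2.2) gives $\bar J(|D|+|D'|)\ge c\,\mathcal E(\Gamma)W^2/|I|^2$. This proves (2.6).

For (2.7), use Lemma 2.5(iii) and $a<1$. There is an integer $\rho=\rho(\underline m,\overline M,a)\ge1$ such that $V(U)\ge\underline m|U|/2$ for every interval $U$ inside a domain with $|U|\ge\rho\Gamma$. If $|D|<\rho\Gamma$ we have instead $V(D)\ge\Gamma\ge|D|/\rho$. With $c_0=\min(\underline m/2,1/\rho)$, it follows that
$$V\big(D\cap[x,\infty)\big)\ge c_0\,\big|(D-\rho\Gamma)\cap[x,\infty)\big|\qquad(x\le\max D).$$
Indeed, the right side vanishes unless $[x,\max D]$ has more than $\rho\Gamma$ sites, and in that case one of the two preceding bounds applies. The symmetric inequality holds for $D'$ and $D'+\rho\Gamma$. Summing back, (2.8) is at least
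$$c_0^2\sum_{i\in D,\,j\in D'}\bar J(j-i+2\rho\Gamma)\ge c\,c_0^2\rho^{-2}\sum_{i\in D,\,j\in D'}\bar J(j-i+\Gamma).$$
This proves (2.7). ∎

**Stability.** An interval $I$ is *$(\Gamma,\eta)$-stable* for $\sigma$ if
$$G(u)\le2\mathcal E(|I|)+\eta P_\Gamma(u)\quad\text{for every $\Gamma$-coarse profile $u$ on }I.$$
Let $K$ be an interval whose length is a power of $2$, subdivided dyadically. A *window* of $K$ is a union of two adjacent dyadic subintervals of equal length. There are at most $4|K|/\Gamma$ windows of length at least $\Gamma$. Every interval $I\subset K$ with $|I|\ge2$ lies in a window of length at most $4|I|$.

**Lemma 2.7.** *There is $C_1=C_1(J)$ with the following property. Given $\underline m,\overline M>0$, there are $\eta\in(0,1)$ and $\Gamma_*$ such that the following holds for $\Gamma\ge\Gamma_*$. Suppose that all windows of $K$ of length at least $\Gamma$ are $(\Gamma,\eta)$-stable. Suppose that $\sigma$ is $(\Gamma,m,M)$-ordered on an interval $K'\subset K$, with $m\ge\underline m$ and $0\le M\le\overline M$. Then $\sigma$ is $(2\Gamma,m,2^{a-1}(M+C_1))$-ordered on $K'$.*

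*Proof.* Let $I\subset K'$ and let $u$ be optimal for $T_\Gamma(I)$. Assume first that $W=W(u)\ge1$.

Take a window $\hat I\supset I$ with $|\hat I|\le4|I|$, and extend $u$ to $\hat I$ by prolonging its first and last domains. The extension is $\Gamma$-coarse. Each new pair in $\sum^u$ joins one of the two added intervals to its complement. So $G$ and $P_\Gamma$ change by at most $C\mathcal E(|I|)$, and stability of $\hat I$ gives
$$G(u)\le C\mathcal E(|I|)+\eta P_\Gamma(u).\tag{2.9}$$
Choose $\eta\le c_1/4$, and $\Gamma_*$ such that $\delta(\Gamma)\le c_1/4$ for $\Gamma\ge\Gamma_*$. By (2.5), (2.7) and (2.9),
$$\bar G(u)\le C\mathcal E(|I|)+\tfrac12\bar G(u).$$
Thus $\bar G(u)\le2C\mathcal E(|I|)$, with a constant that does not depend on $\underline m$ or $\overline M$. By (2.6) and (2.3),
$$W^3\le C(|I|/\Gamma)^{2+(1+\alpha)/2}=C(|I|/\Gamma)^{3a}.$$
Therefore $2\Gamma(W+1)\le C_1\psi_\Gamma(|I|)$, and this also holds when $W=0$. Using $u$ as a trial profile at scale $2\Gamma$,
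$$T_{2\Gamma}(I)\ge T_\Gamma(I)-2\Gamma(W+1)\ge m|I|-(M+C_1)\psi_\Gamma(|I|).$$
Since $\psi_\Gamma\le2^{a-1}\psi_{2\Gamma}$, the lemma follows. ∎

## 3 Proof of Theorem 2.1

In this section and the next, (S) holds and the law of $h_0$ is symmetric. The theorem follows from the next proposition.

**Proposition 3.1.** *Let $\beta_c<\beta_0<\beta_1\le\beta_2\le\infty$ with $\beta_1$ finite. Put $\bar m=m^*(\beta_0)^2/m^*(\beta_2)$ and let $0<\varepsilon<\bar m/4$. There is $s_0>0$ such that $m(\beta,\theta)\ge\bar m-2\varepsilon$ for all finite $\beta\in[\beta_1,\beta_2]$ and all $s\le s_0$.*

The choice $\beta_2=\infty$ already gives the phase transition. For the full statement, recall that $m^*$ is continuous on $(\beta_c,\infty)$ by [Ra, Corollary 1], and hence on $(\beta_c,\infty]$. So the compact set $[\beta_1,\infty]$ is covered by finitely many intervals on each of which, for a suitable $\beta_0$, the number $\bar m$ is as close as we wish to $m^*(\beta)$. Together with the Remark in Section 2, this proves Theorem 2.1.

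For an event $\mathcal A$ depending on the spins in $I$, put
$$Q_I(\mathcal A)=\mathbb E\sup_{\xi\in\{-1,1\}^{\mathbb Z}}\mu^\xi_I(\mathcal A).$$
The supremum depends only on the fields in $I$. Let $I,I'\subset K$ be disjoint, and let $\mathcal A'$ depend on the spins in $I'$. The DLR equations and the independence of the fields give
$$Q_K(\mathcal A)\le Q_I(\mathcal A),\qquad Q_K(\mathcal A\cap\mathcal A')\le Q_I(\mathcal A)\,Q_{I'}(\mathcal A').\tag{3.1}$$
We need two estimates, whose proofs are postponed to Section 4.

**Lemma 3.2.** *In the setting of Proposition 3.1 there is $M$ such that the following holds for all large $\Gamma$, uniformly in $\beta\in[\beta_1,\beta_2]$. If $|K|\le\Gamma^2$ and $\theta\sum_{i\in K}|h_i|\le1$, then for every $\xi$,*
$$\mu^\xi_K\big(\sigma\text{ is not }(\Gamma,\bar m-\varepsilon,M)\text{-ordered on }K\big)\le1/\Gamma.$$

**Lemma 3.3.** *Given $\beta_1,\eta,A'>0$, there are $s_1>0$ and $\Gamma_1$ such that the following holds for $\beta\ge\beta_1$ and $s\le s_1$. Let $\Gamma=2^g\ge\Gamma_1$ and $|I|=2^n\ge\Gamma$. Let $t$ satisfy*
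$$\max(1,n-g)\le t\le2g,\qquad t\le A'b_j\quad(g\le j\le n).$$
*Then $Q_I\big(I\text{ is not }(\Gamma,\eta)\text{-stable}\big)\le2e^{-t}$.*

*Proof of Proposition 3.1.*

**Choice of the constants and of the scales.** Let $M_*=C_1/(2^{1-a}-1)$, which is the fixed point of $x\mapsto2^{a-1}(x+C_1)$. Take $M$ from Lemma 3.2, enlarged so that $M\ge\max(6,8M_*)$. Take $\eta$ and $\Gamma_*$ from Lemma 2.7 with $\underline m=\bar m/2$ and $\overline M=2M$.

Let $A=C_0/((1-a)\ln2)$ and
$$t_j=\min_{i\ge0}\{Ab_i+|i-j|/10\}.$$
Then $t_j\le Ab_j$ and $|t_{j+1}-t_j|\le1/10$. By (S),
$$\sum_j2^{-(1-a)t_j}\le\sum_ie^{-C_0b_i}\sum_j2^{-(1-a)|i-j|/10}<\infty.\tag{3.2}$$
In particular $t_j\to\infty$. Starting from a large integer $n_0$, define
$$r_k=\lceil t_{n_k}\rceil,\qquad n_{k+1}=n_k+r_k,\qquad L_k=2^{n_k},\qquad R_k=2^{r_k}=L_{k+1}/L_k.$$
If $n_0$ is large, then $10\le r_k\le n_k/5$ and $2^{(a-1)r_k}\le1/16$ for all $k$. The Lipschitz bound on $t_j$ then gives
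$$r_{k+1}\le1.2\,r_k,\qquad r_k\le2t_j\quad(n_k\le j\le n_{k+2}).\tag{3.3}$$
Set
$$m_0=\bar m-\varepsilon,\qquad m_{k+1}=m_k-M\psi_{L_k}(L_{k+1})/L_{k+1}.$$
Then $m_{k+1}\ge m_k-2MR_k^{a-1}$. By (3.2), for $n_0$ large we have $m_k\ge\bar m-2\varepsilon\ge\bar m/2$ for all $k$. We also take $L_0$ large enough for Lemmas 2.7, 3.2 and 3.3, the last with $A'=20A$.

Call an interval $K$ of length $L_{k+1}$ *$k$-good* if $\sigma$ is $(L_k,m_k,M)$-ordered on $K$. Let $q_k=Q_K(K\text{ is not $k$-good})$. We claim that, for $s$ small,
$$q_k\le R_k^{-4}\quad\text{for all }k.\tag{3.4}$$
For $k=0$, Lemma 3.2 and Markov's inequality give
$$q_0\le L_0^{-1}+L_1\,\mathbb P(\theta|h_0|>1/L_1)\le L_0^{-1}+L_1^3s^2 .$$
Since $R_0^4\le L_0^{4/5}$, we may fix $s_0\le s_1$ so that (3.4) holds for $k=0$ and $s\le s_0$.

**The inductive step.** Let $|K|=L_{k+2}$ and cut $K$ into $R_{k+1}$ blocks of length $L_{k+1}$. Suppose that:

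(a) at most one block is not $k$-good;

(b) for each $\Gamma\in\{L_k,2L_k,4L_k,\dots,L_{k+1}/2\}$, all windows of $K$ of length at least $\Gamma$ are $(\Gamma,\eta)$-stable.

We show that $K$ is $(k+1)$-good. Let $K'$ be a maximal run of $k$-good blocks. An interval $I\subset K'$ consists of at most $|I|/L_{k+1}$ whole blocks and at most two parts of blocks. By (2.4) and the definition of $m_{k+1}$, $\sigma$ is $(L_k,m_{k+1},2M)$-ordered on $K'$.

Now apply Lemma 2.7 $r_k$ times. The third parameter never exceeds $2M$, and it ends below $M_*+2^{(a-1)r_k}\,2M\le M/4$. So $\sigma$ is $(L_{k+1},m_{k+1},M/4)$-ordered on $K'$.

A general interval $I\subset K$ consists of at most two intervals lying in such runs and one interval $I_0$ in the bad block. By (2.4), $T_{L_{k+1}}(I_0)\ge m_{k+1}|I_0|-3L_{k+1}$. Hence
$$T_{L_{k+1}}(I)\ge m_{k+1}|I|-\tfrac M2\psi_{L_{k+1}}(|I|)-3L_{k+1}\ge m_{k+1}|I|-M\psi_{L_{k+1}}(|I|),$$
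as required.

Condition (b) involves at most $8R_kR_{k+1}$ pairs of a scale and a window. By (3.3) and $r_k\le n_k/5$, Lemma 3.3 applies to each of them with $t=10r_k$. Using (3.1) and (3.4) at level $k$,
$$q_{k+1}\le R_{k+1}^2q_k^2+16R_kR_{k+1}e^{-10r_k}\le R_k^{-5.6}+16R_k^{-7.8}\le R_k^{-4.8}\le R_{k+1}^{-4}.$$
This proves (3.4).

**Conclusion.** Let $|K|=L_{k+1}$ and cut $K$ into intervals $B$ of length $L_k$. For any profile, an interval $B$ containing no wall contributes at most $|S(B)|$ to $\sum u_i\sigma_i$. Any other contributes at most $L_k$, which is less than the penalty for its wall. So $T_{L_k}(K)\le\sum_B|S(B)|$.

If $K$ is $k$-good, then $T_{L_k}(K)\ge m_{k+1}|K|$. By the DLR equations and translation invariance,
$$\mathbb E\,\mu^+\big(|S(B)|\big)\ge(1-q_k)(\bar m-2\varepsilon)L_k.\tag{3.5}$$

Fix $\ell$, a power of $2$, and put $m^{(\ell)}=\ell^{-1}\mathbb E\,\mu^+_{[1,\ell]}(S([1,\ell]))\ge0$. By FKG, $m^{(\ell)}\to m(\beta,\theta)$ as $\ell\to\infty$. Cut $B$ into $N=L_k/\ell$ intervals $U_1,\dots,U_N$ of length $\ell$.

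Under $\mu^+$, the conditional mean of $S(U_p)$ given the spins in $U_1,\dots,U_{p-1}$ lies between $\mu^-_{U_p}(S(U_p))$ and $\mu^+_{U_p}(S(U_p))$. As $p$ varies, each of these two bounds forms an i.i.d. sequence, bounded by $\ell$, with mean $-\ell m^{(\ell)}$ and $\ell m^{(\ell)}$ respectively. Subtracting the conditional means from $S(B)$ leaves a martingale with increments bounded by $2\ell$. Therefore
$$\mathbb E\,\mu^+\big(|S(B)|\big)\le N\ell\,m^{(\ell)}+4\ell\sqrt N.$$
Compare with (3.5), let $k\to\infty$, and then let $\ell\to\infty$. This gives $m(\beta,\theta)\ge\bar m-2\varepsilon$. ∎

## 4 Probabilistic estimates

**Proof of Lemma 3.2.** Write $m_-=m^*(\beta_0)$ and $m_+=m^*(\beta_2)$. Choose $\varepsilon'>0$ such that
$$\frac{m_-^2-\varepsilon'}{m_++2\varepsilon'}-2\varepsilon'\ge\bar m-\varepsilon,$$
and let $\ell=\lceil1/\varepsilon'\rceil\Gamma$. In this proof, constants may depend on $\beta_0,\beta_1,\beta_2$ and $\varepsilon'$.

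Let $U\subset K$ be a union of $n$ consecutive intervals $B_1,\dots,B_n$ of length $\ell$, and put $\Theta=\sum_pS(B_p)^2$. Let $\nu$ be the Gibbs measure on $U$ with plus boundary condition and no field. Put
$$\lambda=\tfrac12(\beta-\beta_0)\min_{r\le\ell}J(r),\qquad\text{so that}\quad\lambda\ell^2\ge c\beta\,\mathcal E(\ell).$$
The probability measure $\nu'$ proportional to $e^{-\lambda\Theta}\nu$ is an Ising measure with plus boundary condition. Its couplings, with the inverse temperature included, are at least $\beta J-2\lambda\ge\beta_0J$ inside each $B_p$, and equal $\beta J$ otherwise. By the Griffiths inequalities $\nu'(\sigma_i)\ge m_-$, and so $\nu'(\Theta)\ge n\ell^2m_-^2$. Jensen's inequality gives
$$\nu(e^{-\lambda\Theta})=1/\nu'(e^{\lambda\Theta})\le e^{-\lambda n\ell^2m_-^2}.$$
Changing the boundary condition and inserting the field changes the Hamiltonian on $U$ by at most $2\mathcal E(n\ell)+1$. Hence, for every $\xi$,
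$$\mu_U^\xi\big(\Theta\le(m_-^2-\varepsilon')n\ell^2\big)\le\exp\big\{\beta\,[\,4\mathcal E(n\ell)+2-c\,n\,\mathcal E(\ell)\,]\big\}\le e^{-\beta_1\mathcal E(\ell)}.\tag{4.1}$$
By (2.3), the last inequality holds for all $n\ge n_*$, where $n_*$ does not depend on $\Gamma$ or $\beta$.

Next, for $\Gamma$ large, every interval $B\subset K$ of length $\ell$ satisfies
$$\mu_B^\xi\big(|S(B)|>(m_++2\varepsilon')\ell\big)\le Ce^{-c\ell}.\tag{4.2}$$
This is trivial if $\beta_2=\infty$, since then $m_+=1$. Otherwise the field changes probabilities by a factor at most $e^{2\beta_2}$, so we may remove it. Choose $r$ such that the mean of $S([1,r])$ in the volume $[1,r]$, with plus boundary condition at $\beta_2$, is at most $(m_++\varepsilon')r$. By the FKG and Griffiths inequalities, the same bound holds for the absolute value of the mean under every boundary condition and every $\beta\le\beta_2$. Cutting $B$ into intervals of length $r$ and a remainder, (4.2) follows from the Azuma–Hoeffding inequality.

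There are at most $\Gamma^4$ choices of $U$ and of $B$. By the DLR equations and (2.3), for $\Gamma$ large none of the events in (4.1), with $n\ge n_*$, or in (4.2) occurs, except with $\mu_K^\xi$-probability at most $1/\Gamma$. When none occurs, (2.4) gives, for $n\ge n_*$,
$$T_\Gamma(U)\ge\sum_p|S(B_p)|-2\Gamma n\ge\frac{\Theta}{(m_++2\varepsilon')\ell}-2\varepsilon'n\ell\ge(\bar m-\varepsilon)|U|.$$
Any interval $I\subset K$ is either shorter than $n_*\ell$, or is the union of such a $U$ and a remainder shorter than $\ell$. In both cases $T_\Gamma(I)\ge(\bar m-\varepsilon)|I|-n_*\ell-2\Gamma$. Since $\psi_\Gamma\ge\Gamma$, we may take $M=n_*\lceil1/\varepsilon'\rceil+2$. ∎

**Proof of Lemma 3.3.** Let $F(h)=\beta^{-1}\ln Z^0_I[h]$ and $\Delta(u)=F(uh)-F(h)$. Note that $F(-h)=F(h)$. The change of variables $\sigma\mapsto u\sigma$ gives
$$\mu_I^0\big(e^{\beta G(u)}\big)=e^{\beta\Delta(u)}.$$
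Also $\mu_I^\xi\le e^{2\beta\mathcal E(|I|)}\mu_I^0$. Therefore, for every $\xi$,
$$\mu^\xi_I\big(G(u)>2\mathcal E(|I|)+\eta P_\Gamma(u)\big)\le e^{-\beta[\eta P_\Gamma(u)-\Delta(u)]}.\tag{4.3}$$
We shall prove that, with $\mathbb P$-probability at least $1-e^{-t}$,
$$\Delta(u)\le\tfrac\eta2P_\Gamma(u)\quad\text{for all $\Gamma$-coarse }u.\tag{4.4}$$
This suffices. Constant profiles have $G=0$, and there are at most $2\cdot2^{nW}$ profiles with $W$ walls. So on the event (4.4), by (2.5) and (4.3), the interval $I$ is unstable with $\mu_I^\xi$-probability at most
$$2\sum_{W\ge1}\big(2^ne^{-c\eta\beta\mathcal E(\Gamma)}\big)^W\le e^{-t}.\tag{4.5}$$
The last inequality holds for $\Gamma$ large, because $n\le3g$, $t\le2g$ and $\mathcal E(\Gamma)\ge c\Gamma^{\alpha/2}$.

*Increments.* Let $u,u'$ be profiles which differ exactly on a set $X$, and let $Y=F(uh)-F(u'h)$. We claim that
$$\mathbb Ee^{\lambda Y}\le e^{C\lambda^2s^2|X|}\qquad(0\le\lambda\le1).\tag{4.6}$$
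Changing the sign of $h_i$ changes $F$ by at most $2\theta|h_i|$. It also changes $F$ by at most $2\mathcal E(1)$, as one sees by reversing $\sigma_i$ at the same time. Let $\gamma_i$ be the smaller of these two bounds.

Condition on all the $|h_i|$ and on the fields outside $X$. Then $Y$ is an odd function of the independent symmetric signs in $X$, and it changes by at most $2\gamma_i$ when the sign at $i$ is changed. The bounded differences inequality [Mc] bounds the conditional mean of $e^{\lambda Y}$ by $\prod_{i\in X}e^{\lambda^2\gamma_i^2/2}$. Since $\gamma_i^2\le C\min(\theta^2h_i^2,1)$, we have $\mathbb Ee^{\lambda^2\gamma_i^2/2}\le1+C\lambda^2s^2$ for $\lambda\le1$. This gives (4.6).

*Coarse graining.* For $0\le j\le n$, let $u^j$ be the profile equal, on each dyadic block of length $2^j$, to the majority sign of $u$ on that block, with ties counted as $+1$. Thus $u^0=u$ and $u^n$ is constant. For $j<n$, let $\mathcal X_j$ be the set of blocks of length $2^j$ on which $u^j\ne u^{j+1}$, and let $N_j=|\mathcal X_j|$.

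The parent of a block in $\mathcal X_j$ contains at least $2^{j-1}$ sites of each sign of $u$. Hence $N_j\le2W(u)$, and there are at least $N_j4^{j-1}$ pairs at distance less than $2^{j+1}$ on which $u$ disagrees. For a pair at distance $d$, (2.2) gives
$$\sum_{j\ge g:\ 2^{j+1}>d}\bar J(2^j)\le C\bar J(d+\Gamma).$$
Together with (2.5), this shows that for $\Gamma$-coarse $u$,
$$W(u)\mathcal E(\Gamma)+\sum_{j\ge g}N_j\mathcal E(2^j)\le CP_\Gamma(u).\tag{4.7}$$

We have $\Delta(u)=\sum_{j<n}Y_j$, where $Y_j=F(u^jh)-F(u^{j+1}h)$. Since $F$ is even, $Y_j$ depends on $u$ only through $(\mathcal X_j,\dots,\mathcal X_{n-1})$. It vanishes if $\mathcal X_j$ is empty. Put
$$\tau_i=t+2(n-i),\qquad\lambda_j^{-1}=1+s\sqrt{2^j/t}.$$
For a given sequence $(\mathcal X_j,\dots,\mathcal X_{n-1})$, by (4.6) and Markov's inequality, the bound
$$Y_j\le Cs^2\lambda_j2^jN_j+\lambda_j^{-1}\sum_{i\ge j}\tau_iN_i\tag{4.8}$$
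fails with probability at most $\exp\{-\sum_{i\ge j}\tau_iN_i\}$. The sum of these probabilities, over all $j$ and all sequences with $\mathcal X_j\ne\emptyset$, is at most
$$\prod_{i<n}(1+e^{-\tau_i})^{2^{n-i}}-1\le\exp\Big\{e^{-t}\sum_{p\ge1}(2/e^2)^p\Big\}-1\le e^{-t}.$$
Outside this exceptional event, we sum (4.8) over $j$. We use
$$s^2\lambda_j2^j\le s\sqrt{t2^j},\qquad\sum_{j\le i}\lambda_j^{-1}\le n+4s\sqrt{2^i/t},\qquad\tau_i\ge t,$$
and obtain, for every $u$,
$$\Delta(u)\le\sum_{i<n}N_i\Big[Cs\sqrt{t2^i}\;\frac{\tau_i}t+n\tau_i\Big].\tag{4.9}$$
Here $\tau_i/t\le3+2(g-i)_+$ and $n\tau_i\le Cg^2$. Since $N_i\le2W(u)$, the terms with $i<g$ add up to at most $CW(u)[s\sqrt{t\Gamma}+g^3]$. For $g\le i\le n$, the hypothesis on $t$ reads $\sqrt{t2^i}\le\sqrt{A'}\,\mathcal E(2^i)$. By (4.7), for every $\Gamma$-coarse $u$,
$$\Delta(u)\le C\big[s\sqrt{A'}+g^3/\mathcal E(\Gamma)\big]P_\Gamma(u).$$
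This gives (4.4) for $s$ small and $\Gamma$ large. ∎

**Proof of Theorem 2.4.** We repeat the proof of Proposition 3.1 with $n_0=0$, $m_0=1$ and $\underline m=\frac12$, and with $t_j$ replaced by $t_j+\kappa\bar b$. The constant $\kappa>0$ is small and is fixed after $M$ and $\eta$. For $\bar b$ large, all the $r_k$ are large and (3.3) holds for the modified sequence. The bound $r_k\le n_k/5$ is lost, but it was needed only for Lemmas 3.2 and 3.3. We now adapt Lemma 2.7 and replace these two lemmas.

First, since $J$ is convex, we may take $w(n)=J(n)-2J(n+1)+J(n+2)\ge0$ in (2.1), so that $\bar J=J$. Then $\delta\equiv0$, and Lemma 2.7 holds with $\Gamma_*=1$.

Second, we claim that the conclusion of Lemma 3.3 holds for all $\Gamma=2^g\ge1$, provided that
$$\max(1,n-g)\le t\le20(t_j+\kappa\bar b)\qquad(g\le j\le n),$$
where $t_j$ is the original sequence. The variable $Y$ in (4.6) is centred given the fields outside $X$, and it is $2\theta$-Lipschitz in each $h_i$. As in [COP, Section 4], we write $Y$ as a sum of martingale differences and symmetrize each of them. With $h_0'$ an independent copy of $h_0$, this gives, for all $\lambda>0$,
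$$\mathbb Ee^{\lambda Y}\le\big[\mathbb E\cosh(2\lambda\theta(h_0-h_0'))\big]^{|X|}\le e^{4\lambda^2\theta^2|X|}.$$
We may therefore take $\lambda_j^{-1}=\theta\sqrt{2^j/t}$. Then (4.9) holds with $\theta$ in place of $s$ and without the term $n\tau_i$. Since $\inf_jb_j>0$, we get
$$\Delta(u)\le C\max_{g\le j\le n}(\theta^2t/b_j)^{1/2}\,P_\Gamma(u)\le C(\theta^2+\kappa)^{1/2}P_\Gamma(u).$$
This gives (4.4) for $\kappa$ small and $\bar b$ large. Under the same conditions (4.5) holds, because $n+t\le C(1+g)+40\kappa\beta$ and $\mathcal E(\Gamma)\ge c(1+g)$. The claim is proved.

Third, let $|K|=L_1=R_0$ and suppose that all windows of $K$ are $(1,\eta)$-stable. For $I\subset K$ take $u=\sigma$ on $I$, so that $v\equiv1$ and $G(u)\ge2P_1(u)$. The argument for (2.9) applies to this $u$. With (2.5) and (2.3) it gives $W(u)\le C\mathcal E(|I|)\le C\psi_1(|I|)$. Hence
$$T_1(I)\ge|I|-2(W(u)+1)\ge|I|-M\psi_1(|I|),$$
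with $M$ depending only on $J$. Therefore $q_0\le8R_0e^{-10r_0}\le R_0^{-4}$.

The rest of the proof is unchanged, and by (3.2) it yields
$$2\,\mathbb E\,\mu^+(\sigma_0=-1)=1-m(\beta,\theta)\le2M\sum_kR_k^{a-1}\le C\,2^{-(1-a)\kappa\bar b}.$$
Markov's inequality completes the proof. ∎

## 5 Proof of Theorem 2.2

Here $J\ge0$ is only assumed to be summable, and the law of $h_0$ need not be symmetric. We suppose that $\mathbb P[\mu^+(\sigma_0)>\mu^-(\sigma_0)]>0$ and deduce (S).

Let $\Phi_\Lambda(h)=\beta^{-1}\ln(Z^+_\Lambda[h]/Z^-_\Lambda[h])$. Let $h,h'$ differ only on a finite interval $I\subset\Lambda$. Deleting the interaction between $I$ and its complement changes each $\beta^{-1}\ln Z^\pm_\Lambda$ by at most $\mathcal E(|I|)$. After this deletion the ratio no longer depends on the fields in $I$. Hence $|\Phi_\Lambda(h)-\Phi_\Lambda(h')|\le4\mathcal E(|I|)$. As $\Lambda\uparrow\mathbb Z$, this difference converges to
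$$\Psi(h,h')=\frac1\beta\ln\frac{\mu^+[h']\big(e^{\beta\theta\sum_i(h_i-h_i')\sigma_i}\big)}{\mu^-[h']\big(e^{\beta\theta\sum_i(h_i-h_i')\sigma_i}\big)}.\tag{5.1}$$
Thus $\Psi$ is translation invariant and bounded by $4\mathcal E(|I|)$. It is antisymmetric, and $\Psi(h,h'')=\Psi(h,h')+\Psi(h',h'')$.

Let $\tilde h$ be an independent copy of $h$, and let $h^U$ be $h$ with its values on $U$ replaced by those of $\tilde h$. Let $\mathcal F_i$ be generated by $(h_j)_{j\le i}$, and put
$$X_i=\mathbb E\big[\Psi(h,h^{\{i\}})\,\big|\,\mathcal F_i\big].$$
This sequence is stationary and ergodic, and it is bounded by $4\mathcal E(1)$. Exchanging $h_i$ and $\tilde h_i$ shows that $\mathbb E[X_i|\mathcal F_{i-1}]=0$. For $1\le i\le n$ we have $\mathbb E[\Psi(h^{[i+1,n]},h^{[i,n]})|\mathcal F_n]=X_i$. Summing over $i$ gives
$$\Big|\sum_{i=1}^nX_i\Big|=\Big|\mathbb E\big[\Psi(h,h^{[1,n]})\,\big|\,\mathcal F_n\big]\Big|\le4\mathcal E(n)\quad\text{a.s.}\tag{5.2}$$

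We check that $\omega^2:=\mathbb EX_0^2>0$. By antisymmetry,
$$\mathbb E[X_0\arctan h_0]=\tfrac12\,\mathbb E\big[\Psi(h,h^{\{0\}})(\arctan h_0-\arctan\tilde h_0)\big].$$
By (5.1) and FKG the integrand on the right is nonnegative. It is positive when $h_0\ne\tilde h_0$ and $\mu^+[h^{\{0\}}](\sigma_0)>\mu^-[h^{\{0\}}](\sigma_0)$. This event has positive probability, because $h_0$ is nondegenerate and independent of $h^{\{0\}}$. So $\omega>0$.

We now use the Skorokhod embedding for martingales [HH, Theorem A.1]. On a suitable probability space, $\sum_{i\le n}X_i=\mathbf B(\zeta_1+\dots+\zeta_n)$ for all $n$, where $\mathbf B$ is a standard Brownian motion and $\zeta_n\ge0$. The variables $\zeta_n-X_n^2$ are martingale differences bounded in $L^2$. Each $\zeta_n$ is the exit time of the Brownian increment from a random subinterval of $[-4\mathcal E(1),4\mathcal E(1)]$.

By the strong law for martingales and the ergodic theorem, $(\zeta_1+\dots+\zeta_n)/n\to\omega^2$ almost surely. Together with (5.2), this shows that almost surely, for all large $j$,
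$$\sup_{x\le\omega^22^{j-1}}|\mathbf B(x)|\le4\mathcal E(2^j)+4\mathcal E(1)\le8\mathcal E(2^j).$$
The increments $\mathbf B(\omega^22^{j-1})-\mathbf B(\omega^22^{j-2})$ are independent centred gaussian variables of variance $\omega^22^{j-2}$. Almost surely, only finitely many of them exceed $16\mathcal E(2^j)$ in absolute value. By the second Borel–Cantelli lemma, with $\mathcal N$ a standard gaussian variable,
$$\sum_j\mathbb P\big[|\mathcal N|>32\sqrt{b_j}/\omega\big]<\infty.$$
Since $\mathbb P[|\mathcal N|>x]\ge ce^{-x^2}$, condition (S) holds with $C_0=2^{10}/\omega^2$. ∎
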